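# The affine Cremona group acts on a tree: wild automorphisms, free quotients and exotic automorphisms in every dimension n ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be any field and $n\ge 3$. We construct an action of $\operatorname{Aut}(\mathbb A^n_k)$ on a simplicial tree in which the tame subgroup and every algebraic subgroup fix a vertex, but the whole group does not. We deduce four results.

- Wild automorphisms exist in every dimension $n\geq3$ and every characteristic.
- The group is not generated by its algebraic subgroups, so the exponential generators conjecture is false.
- The group is acylindrically hyperbolic, and its Jacobian one subgroup is not simple.
- The group has automorphisms that are the identity on the tame subgroup and are not inner up to field automorphisms. So the theorem of Kraft and Stampfli does not extend to the full group in any dimension $n\ge3$.

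## 1. Introduction

Throughout, $k$ is an arbitrary field, $n\ge3$ and $m=n-2$. We put
$$B=k[x_1,\dots,x_n],\qquad y=x_{n-1},\quad z=x_n,\qquad G=\operatorname{Aut}_k(B)\cong\operatorname{Aut}(\mathbb A^n_k).$$
An automorphism is *elementary* if it replaces one variable $x_i$ by $\lambda x_i+h$, with $\lambda\in k^*$ and $h$ a polynomial in the other variables, and fixes those other variables. The elementary automorphisms generate the *tame* subgroup, which contains the affine group. Elements outside it are *wild*.

An element $g$ is *locally finite* if the degrees of its powers are bounded. Examples are elements of algebraic subgroups and exponentials of locally nilpotent derivations. We write $SG$ for the subgroup of elements of Jacobian determinant $1$. An automorphism of the group $G$ is *standard* if it is conjugation by a ring automorphism of $B$, that is, if it is inner up to a field automorphism.

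### Previous results

**Automorphisms of the group.** Déserti [De] proved that every automorphism of $\operatorname{Aut}(\mathbb A^2_{\mathbb C})$ is standard. Kraft and Stampfli [KS] proved that every automorphism of $\operatorname{Aut}(\mathbb A^n_{\mathbb C})$ agrees with a standard one on the tame subgroup. For $n=3$, Stampfli [St] extended this to a family of wild elements containing Nagata's. Automorphisms respecting the ind-group structure are inner [KYE]. The general case was open for every $n\ge3$.

**Wild automorphisms.** In dimension two all automorphisms are tame, by the theorem of Jung and van der Kulk. Shestakov and Umirbaev [SU] proved that Nagata's automorphism of $\mathbb A^3$ is wild in characteristic zero. In September 2026, Kuroda [Ku] extended this to characteristic at least $7$. As he records, the existence of wild automorphisms remained open for $n\ge4$.

**Generators.** The exponential generators conjecture [vdE, §2.1] predicts that in characteristic zero $G$ is generated by affine maps and exponentials of locally nilpotent derivations. See also Popov [Po, Problem 2.1]. Furter and Maubach [FM] asked the weaker question of whether locally finite automorphisms generate $G$.

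**Normal subgroups.** Danilov [Da] showed that the Jacobian one group is not simple in dimension two. Minasyan and Osin [MO] proved that $\operatorname{Aut}(\mathbb A^2_k)$ is acylindrically hyperbolic, and expected this to fail for $n\geq 3$. Lamy and Przytycki [LP] proved acylindrical hyperbolicity of the tame subgroup for $n=3$ in characteristic zero. Simplicity of the abstract group $SG$ was open for $n\ge3$; see [Bl].

### New results

All four theorems hold for every field $k$ and every $n\ge3$. Let $\kappa=\max(|k|,\aleph_0)$, which is the cardinality of $G$.

**Theorem A.** *Put $a=(x_1\cdots x_{n-2})^2$ and $p=ay+z^2$. The automorphism*
$$(x_1,\ \dots,\ x_{n-2},\ \ y-2zp-ap^2,\ \ z+ap)$$
*is wild.*

**Theorem B.** *There is a homomorphism $\rho$ from $G$ onto a free group of rank $\kappa$ whose kernel contains all tame and all locally finite automorphisms. Its restriction to $SG$ is still onto.*

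So the exponential generators conjecture is false, and the question of Furter and Maubach has a negative answer. The group $SG$ is neither simple nor perfect. Every group of cardinality at most $\kappa$ is a quotient of $G$ and of $SG$ through $\rho$, so neither group is Hopfian.

Here is an explicit example for $\operatorname{char}k\ne2$. With $p=x^2y+z^2$, the automorphism
$$\bigl(x,\ \ y-2xyz-p^2+6z^2p+6xzp^2+2x^2p^3,\ \ z+xp\bigr)\tag{1}$$
of $\mathbb A^3$ is not a product of tame and locally finite automorphisms.

**Theorem C.** *There is an injective homomorphism $u\mapsto\theta_u$ from the direct product of $\kappa$ copies of $(k,+)$ to $\operatorname{Aut}(G)$ with the following properties.*

1. *Each $\theta_u$ is the identity on the tame subgroup.*
2. *On each subgroup of bounded degree, $\theta_u$ agrees with an inner automorphism of $G$.*
3. *For $u\ne0$, $\theta_u$ is not standard.*

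**Theorem D.** *The group $G$ is acylindrically hyperbolic. In particular, no infinite normal subgroup of $G$ is simple. This applies to the subgroup generated by all $\mathbb G_a$-actions.*

### Method and credit

We consider fibrations of $\mathbb A^n$ whose generic fibre is an affine plane, together with an affine structure on that plane. Such a structure filters $B$. For suitable structures, the singularities of the graded ring force every $\mathbb G_a$-action on $\mathbb A^n$ to select a direction in the plane, *whether or not it preserves the fibration*. This already gives Theorem A. A degree inequality then shows that these structures fit together as the vertices of a tree.

Passing a $\mathbb G_a$-action to a graded ring is Makar-Limanov's technique; see [ML], and [DHM] for arbitrary characteristic. The combinatorics of §4 is modelled on the projection axioms of Bestvina, Bromberg and Fujiwara [BBF]. Birational counterparts of Theorems B and C were obtained by quite different means, using the Sarkisov program, in [BLZ], [BSY] and [Zi].

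Apart from elementary facts, Theorems A–C use only the structure theorem of Bass–Serre theory. Theorem D also uses [MO].

## 2. Plane structures and directions

A *$\mathbb G_a$-action* on a finitely generated $k$-domain $A$ is a $k$-algebra homomorphism $\varphi=\varphi_T:A\to A[T]$ with $\varphi_0=\mathrm{id}$ and $\varphi_S\circ\varphi_T=\varphi_{S+T}$. Here $\varphi_S$ is applied to coefficients. We write $A^\varphi$ for the ring of invariants, and put $\deg_\varphi f=\deg_T\varphi(f)$.

Since $\deg_\varphi$ is additive on products, every factor of a nonzero invariant is invariant. If $\varphi$ is nontrivial, then $\operatorname{trdeg}A^\varphi=\operatorname{trdeg}A-1$; see for instance [CM]. Let $\mathcal A$ be the set of nontrivial $\mathbb G_a$-actions on $B$.

**Definition.** A *plane structure* is a pair $w=(K,V)$ such that:

- $K$ is a subfield of $\operatorname{Frac}B$ containing $k$, and is the fraction field of $R=B\cap K$;
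- the localization $KB=(R\smallsetminus0)^{-1}B$ is a polynomial ring $K[s,t]$ in two variables, and $V=K+Ks+Kt$.

Then $K$ has transcendence degree $n-2$ over $k$ and is algebraically closed in $\operatorname{Frac}B$.

The total degree in $s,t$ depends only on $w$. We denote it by $\deg_w$, and we write $\bar f\in\operatorname{Sym}_K(V/K)$ for the leading form of $f\neq0$. The leading forms of elements of $B$ span the associated graded ring $\operatorname{gr}_wB$. Its degree zero part is $R$, and inverting $R\smallsetminus0$ in it gives $\operatorname{Sym}_K(V/K)$.

A *direction* at $w$ is a $K$-line $L\subset V/K$. An element $f\in B\smallsetminus R$ *points in the direction $L$* if $\bar f=c\ell^N$ with $c\in K^*$ and $\ell\in L$. An element points in at most one direction.

**Definition.** The structure $w$ is *anchored* if $\operatorname{gr}_wB$ is a finitely generated $k$-algebra and every $\mathbb G_a$-action on $\operatorname{gr}_wB$ fixes $R$ pointwise. Let $\mathcal W$ be the set of anchored plane structures.

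The group $G$ acts on $\mathcal A$ by conjugation and on $\mathcal W$ by $g(K,V)=(gK,gV)$.

The next lemma is standard. We include its proof because we need the inequality in all characteristics.

**Lemma 2.1.** *Let $w\in\mathcal W$ and $\varphi\in\mathcal A$. There is a nontrivial $\mathbb G_a$-action $\bar\varphi$ on $\operatorname{gr}_wB$ such that $\deg_{\bar\varphi}\bar f\le\deg_\varphi f$ for all nonzero $f\in B$.*

*Proof.* Write $\deg=\deg_w$ and $\varphi(f)=\sum_i D_i(f)T^i$. Choose $b_1,\dots,b_r\in B$ whose leading forms generate $\operatorname{gr}_wB$. By induction on the degree, every $f$ is a $k$-linear combination of monomials in the $b_j$ of degree at most $\deg f$. In particular some $b_j$ is not invariant, so we can define
$$e=\max\Bigl\{\frac{\deg D_i(b_j)-\deg b_j}{i}\ :\ i\ge1,\ D_i(b_j)\ne0\Bigr\}.$$
Extend $\deg$ to $B[S,T]$ by
$$\deg\sum f_{ij}S^iT^j=\max\bigl(\deg f_{ij}-(i+j)e\bigr).$$
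The associated graded rings of $B[T]$ and $B[S,T]$ are $(\operatorname{gr}_wB)[T]$ and $(\operatorname{gr}_wB)[S,T]$.

We have $\deg\varphi(b_j)=\deg b_j$, so $\deg\varphi(f)\le\deg f$ for all $f$. Equality holds because $D_0(f)=f$. Thus $\varphi$ induces a homomorphism
$$\bar\varphi:\operatorname{gr}_wB\to(\operatorname{gr}_wB)[T]$$
sending $\bar f$ to the leading form of $\varphi(f)$. This gives the inequality.

The maps $T\mapsto0$, $T\mapsto S+T$ and $\varphi_S$ do not increase degrees. Hence the two identities defining an action pass to $\bar\varphi$. Finally, $\bar\varphi$ moves $\bar b_j$ whenever $b_j$ attains the maximum defining $e$. ∎

**Proposition 2.2.** *Let $w\in\mathcal W$ and $\varphi\in\mathcal A$.*

*(a) The set $B^\varphi\smallsetminus R$ is nonempty, and all its elements point in one and the same direction. We denote this direction by $\pi_w(\varphi)$.*

*(b) If $f\in B\smallsetminus R$ points in a direction other than $\pi_w(\varphi)$, then $\deg_wf\le\deg_\varphi f$.*

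*Proof.* The set is nonempty because $\operatorname{trdeg}B^\varphi=n-1>\operatorname{trdeg}R$.

Since $w$ is anchored, $\bar\varphi$ fixes $R$. It therefore extends to a nontrivial action over $K$ on $\operatorname{Sym}_K(V/K)=K[\bar s,\bar t]$. Extend scalars to an algebraic closure $K^{\rm alg}$. A linear form $\lambda\bar s+\mu\bar t$ over $K^{\rm alg}$ is invariant if and only if
$$\lambda\,(\bar\varphi(\bar s)-\bar s)+\mu\,(\bar\varphi(\bar t)-\bar t)=0.$$
The two differences have coefficients in $K$ and are not both zero. So the space of invariant linear forms is defined over $K$ and has dimension at most one.

Let $f\in B^\varphi\smallsetminus R$. By Lemma 2.1, $\bar f$ is an invariant binary form of positive degree. All its linear factors over $K^{\rm alg}$ are invariant. Hence the invariant linear forms make up a line, spanned by some $\ell\in V/K$, and $\bar f=c\ell^N$ with $c\in K^*$. This proves (a).

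In (b) we have $\bar f=c\,\ell_1^N$, with $N=\deg_wf$ and $\ell_1$ not invariant. Therefore
$$\deg_\varphi f\ge\deg_{\bar\varphi}\bar f=N\deg_{\bar\varphi}\ell_1\ge N.\qquad∎$$

Note that $\pi_w(\varphi)$ depends only on $w$ and the ring $B^\varphi$.

**Corollary 2.3.** *Let $w\in\mathcal W$ and $g\in G$. At least two of $g(x_1),\dots,g(x_n)$ lie outside $R$, and all those outside $R$ point in the same direction $\delta_w(g)$. If $g$ is tame, then $\delta_w(g)=\delta_w(\mathrm{id})$.*

*Proof.* The first assertion holds because $\operatorname{trdeg}R=n-2$. As $n\geq3$, any two members of a coordinate system are invariant under the action that translates a third member. Proposition 2.2(a) gives the second assertion.

If $h$ is elementary, the coordinate systems of $g$ and $gh$ share $n-1$ members. At least one of these lies outside $R$, so $\delta_w(gh)=\delta_w(g)$. The last assertion follows by induction on word length. ∎

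## 3. Anchored structures and the proof of Theorem A

In this section $R=k[x_1,\dots,x_m]$ and $K=\operatorname{Frac}R$. Let $a\in R$ be a nonzero multiple of $(x_1\cdots x_m)^2$. Let $q\in k[z]$ be monic of degree $d\ge2$. Put
$$p=ay+q(z),\qquad w(a,q)=(K,\ K+Kz+Kp).$$
This is a plane structure, since $KB=K[z,p]$. Let $Y,Z,P$ be the leading forms of $y,z,p$. Their degrees are $d,1,1$, and $Y=-Z^d/a$.

**Proposition 3.1.** *Let $w=(K,V)=w(a,q)$. The monomials $Y^iZ^jP^l$ with $0\le j<d$ form an $R$-basis of $\operatorname{gr}_wB$, so that*
$$\operatorname{gr}_wB\cong R[Y,Z,P]/(aY+Z^d).$$
*Moreover $V\cap B=R\oplus Rz\oplus Rp$, and $w$ is anchored.*

*Proof.* The relation $q(z)+ay-p=0$ is monic of degree $d$ in $z$ over $R[y,p]$. So the elements $y^iz^jp^l$ with $0\le j<d$ span $B$ over $R$. Their leading forms
$$(-1/a)^iZ^{di+j}P^l$$
are $K^*$-multiples of pairwise distinct monomials of $K[Z,P]$. Hence leading forms never cancel in an $R$-linear combination of these elements. This gives the descriptions of $\operatorname{gr}_wB$ and $V\cap B$.

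It remains to show that a $\mathbb G_a$-action on $\operatorname{gr}_wB$ fixes $x_i$ for each $i\le m$. We may extend scalars and assume that $k$ is algebraically closed. By the description just proved, applied over this field, the hypersurface
$$X=\{aY+Z^d=0\}\subset\mathbb A^{m+3}$$
is integral.

The zero set of $x_i$ on $X$ is $E_i=\{x_i=Z=0\}\cong\mathbb A^{m+1}$. It is irreducible of codimension one in $X$. Since $x_i^2$ divides $a$ and $d\ge2$, all partial derivatives of $aY+Z^d$ vanish on $E_i$. So $E_i$ is an irreducible component of the singular locus of $X$, and the connected group $\mathbb G_a$ preserves it.

Along the orbit of a point of $X\smallsetminus E_i$, the function $x_i$ is therefore a polynomial in the group parameter with no zero. It is constant along that orbit. Thus $x_i$ is invariant. ∎

**Proof of Theorem A.** Let $g$ be the endomorphism in the statement. It fixes $R$ and $p$. It is an automorphism, with inverse given by $y\mapsto y+2zp-ap^2$ and $z\mapsto z-ap$.

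Take $w=w(a,z^2)$. The leading forms of $z$ and $g(z)$ are $Z$ and $Z+aP$. So $\delta_w(g)\ne\delta_w(\mathrm{id})$, and $g$ is wild by Corollary 2.3. ∎

**Remark.** Automorphisms of this kind become tame after a variable is added [Sm]. This is consistent with the proof. If $a$ does not involve one of the variables of $R$, then translation in that variable acts on the graded ring, and the structure is not anchored. Our argument also does not cover Nagata's original example, where $a=x_1$.

## 4. The tree

### Translations

Let $w=(K,V)\in\mathcal W$ and let $L$ be a direction at $w$. Choose $s,t\in B$ with $V=K+Ks+Kt$ and $\bar s\in L$. For $r\in R\smallsetminus0$, consider the action over $K$ on $K[s,t]$ given by
$$s\mapsto s,\qquad t\mapsto t+rT.$$
Since $B$ is finitely generated, we can choose $r$ clearing denominators so that $B$ is mapped into $B[T]$. We call any resulting $\tau\in\mathcal A$ a *translation of type $(w,L)$*.

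Its ring of invariants is $B\cap K[s]$, which depends only on $(w,L)$. In particular $\pi_w(\tau)=L$. Also $\deg_\tau f$ is the degree of $f$ in $t$. If $\bar f=c\bar s^N$ with $N\geq1$, this degree is less than $N$. Thus
$$f\text{ points in the direction }L\quad\Longrightarrow\quad\deg_\tau f<\deg_wf.\tag{2}$$

**Lemma 4.1.** *Let $w\ne w'$ be in $\mathcal W$. The direction $\pi_w(\tau)$ is the same for all translations $\tau$ of all types $(w',L')$. We denote it by $\pi_w(w')$.*

*Proof.* Write $w=(K,V)$ and $w'=(K',V')$, and put $R'=B\cap K'$.

Suppose $K\neq K'$. Then $R'\not\subset R$. Otherwise $K$ would be a proper algebraic extension of $K'$ inside $\operatorname{Frac}B$. An element of $R'\smallsetminus R$ is invariant under all the translations in question, and Proposition 2.2(a) applies.

Suppose $K=K'$. Let $\tau_1,\tau_2$ have types $(w',L_1),(w',L_2)$, and assume $\pi_w(\tau_1)\ne\pi_w(\tau_2)$. Then $L_1\ne L_2$. So there are invariants $s_i\in B\cap V'$ of $\tau_i$ with $V'=K+Ks_1+Ks_2$.

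At $w$ the elements $s_1,s_2$ point in different directions, so their leading forms are algebraically independent over $K$. Hence on $KB=K[s_1,s_2]$ we have
$$\deg_w\sum c_{ij}s_1^is_2^j=\max_{c_{ij}\ne0}\,(i\deg_ws_1+j\deg_ws_2).$$
As $\deg_ws_i\ge1$, every element of $w$-degree at most one lies in $V'$. Thus $V\subset V'$, and $V=V'$ by dimension. This contradicts $w\ne w'$. ∎

### The basic inequality

For $\varphi\in\mathcal A$, let $f_\varphi$ be any product of $n-1$ algebraically independent elements of $B^\varphi$. For every $w\in\mathcal W$, one of the factors lies outside the ring $R$ of $w$. So $\deg_wf_\varphi\ge1$, and at $w$ the element $f_\varphi$ points in the direction $\pi_w(\varphi)$.

**Lemma 4.2.** *Let $w\ne w'$ be in $\mathcal W$ and let $\varphi\in\mathcal A$. If $\pi_w(\varphi)\ne\pi_w(w')$, then*
$$\deg_wf_\varphi<\deg_{w'}f_\varphi\qquad\text{and}\qquad\pi_{w'}(\varphi)=\pi_{w'}(w).$$

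*Proof.* Let $\tau$ be a translation of type $(w',\pi_{w'}(\varphi))$. Then $\pi_w(\tau)=\pi_w(w')\ne\pi_w(\varphi)$. Apply Proposition 2.2(b) at $w$ and (2) at $w'$ to obtain
$$\deg_wf_\varphi\le\deg_\tau f_\varphi<\deg_{w'}f_\varphi.$$
If also $\pi_{w'}(\varphi)\ne\pi_{w'}(w)$, then exchanging $w$ and $w'$ would give the opposite inequality. ∎

For $\varphi,\psi\in\mathcal A$ put
$$\Sigma(\varphi,\psi)=\{w\in\mathcal W:\ \pi_w(\varphi)\ne\pi_w(\psi)\}.$$

**Lemma 4.3.** *We have $|\Sigma(\varphi,\psi)|\le\deg_\psi f_\varphi$.*

*Proof.* For $w\in\Sigma(\varphi,\psi)$, Proposition 2.2(b) gives $1\le\deg_wf_\varphi\le\deg_\psi f_\varphi$. So it suffices to show that distinct $w,w'\in\Sigma(\varphi,\psi)$ give different degrees.

If $\pi_w(\varphi)\ne\pi_w(w')$, this is Lemma 4.2. Otherwise $\pi_w(\psi)\ne\pi_w(w')$. Lemma 4.2 for $\psi$ then gives
$$\pi_{w'}(w)=\pi_{w'}(\psi)\ne\pi_{w'}(\varphi).$$
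Lemma 4.2 for $\varphi$, with $w$ and $w'$ exchanged, now gives $\deg_{w'}f_\varphi<\deg_wf_\varphi$. ∎

### Construction of the tree

Call $\varphi$ and $\psi$ *equivalent* if $\Sigma(\varphi,\psi)=\varnothing$, and write $[\varphi]$ for the class of $\varphi$. Actions with the same ring of invariants are equivalent. Define a bipartite graph $\mathcal T$ as follows.

- Its vertices are the elements of $\mathcal W$ and the classes $[\varphi]$.
- For each $w\in\mathcal W$ and each direction $L$ at $w$, there is an edge $(w,L)$. It joins $w$ to the class of the translations of type $(w,L)$.

All constructions are equivariant, so $G$ acts on $\mathcal T$. It preserves the two kinds of vertices, so it acts without inversions. Let $\varphi^0$ be the action $y\mapsto y+T$ fixing the other variables, and put $o=[\varphi^0]$.

**Theorem 4.4.** *The graph $\mathcal T$ is a tree. The tame subgroup fixes $o$. For all $g\in G$,*
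$$\operatorname{dist}(o,go)\le2(n-1)\deg g.$$
*Consequently every subgroup of bounded degree, and every locally finite element, fixes a vertex.*

*Proof.* **There are no circuits.** Fix $w\in\mathcal W$. The function $\pi_w$ is defined on all vertices other than $w$. By Lemma 4.1 it takes the same value at both ends of any edge not containing $w$. At the other end of the edge $(w,L)$ it takes the value $L$. So distinct edges at $w$ lead to distinct components of $\mathcal T\smallsetminus\{w\}$, and no circuit passes through $w$. Every edge contains an element of $\mathcal W$, so there is no circuit.

**The graph is connected.** Every $w$ is adjacent to a class. We show by induction on the size of $\Sigma=\Sigma(\varphi,\psi)$ that $[\varphi]$ and $[\psi]$ are joined by a path of length at most $2|\Sigma|$. This is clear if $\Sigma$ is empty.

Otherwise choose $w\in\Sigma$ with $\deg_wf_\varphi$ minimal. We claim that
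$$\pi_{w'}(\varphi)=\pi_{w'}(w)\quad\text{for all }w'\ne w.\tag{3}$$
If this fails for some $w'$, Lemma 4.2 gives $\deg_{w'}f_\varphi<\deg_wf_\varphi$. So $w'\notin\Sigma$, and $\pi_{w'}(\psi)=\pi_{w'}(\varphi)\ne\pi_{w'}(w)$. Applying Lemma 4.2 to both $\varphi$ and $\psi$ gives
$$\pi_w(\varphi)=\pi_w(w')=\pi_w(\psi).$$
This contradicts $w\in\Sigma$, and proves (3).

By (3), $\varphi$ is equivalent to a translation of type $(w,\pi_w(\varphi))$. So $[\varphi]$ is adjacent to $w$. Let $\tau$ be a translation of type $(w,\pi_w(\psi))$. Then $[\tau]$ is adjacent to $w$, and (3) gives $\Sigma(\tau,\psi)=\Sigma\smallsetminus\{w\}$. This completes the induction.

**Fixed vertices.** The conjugate action $g\varphi^0$ fixes $n-1$ members of the coordinate system of $g$. So $\pi_w(g\varphi^0)=\delta_w(g)$ for every $w$. By Corollary 2.3, tame elements fix $o$.

For any $g$ we may take $f_{g\varphi^0}=g(x_1\cdots x_mz)$. Its degree in $y$ is at most $(n-1)\deg g$. Lemma 4.3 and the path just constructed give the distance bound. Finally, a group acting on a tree without inversions and with a bounded orbit fixes a vertex. ∎

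## 5. Loops in the quotient and the proof of Theorem B

Return to $R=k[x_1,\dots,x_m]$. Fix a monic $q\in k[z]$ whose degree $d\ge2$ is nonzero in $k$. For a nonzero multiple $c\in R$ of $x_1\cdots x_m$, put
$$a=c^2,\qquad p=ay+q(z),\qquad w_c=w(a,q).$$
Consider the two edges
$$e_c=(w_c,KZ),\qquad e_c'=(w_c,K(Z+cP)).$$
Let $q'$ be the derivative of $q$, and define
$$Q=q-c\,qq'\in R[z],\qquad z_c=z+cp,\qquad y_c=\frac{p-Q(z_c)}{a}.$$
Coordinates of this shape are well known; compare [EV].

**Lemma 5.1.** *The assignment $y\mapsto y_c$, $z\mapsto z_c$ defines an $R$-automorphism $g_c\in SG$. The edge $e_c$ joins $o$ to $w_c$, and the edge $e_c'$ joins $w_c$ to $g_co$.*

*Proof.* Modulo $c^2B$ we have $p\equiv q(z)$ and $cp\equiv cq(z_c)$. Therefore
$$q(z)=q(z_c-cp)\equiv q(z_c)-cp\,q'(z_c)\equiv Q(z_c).\tag{4}$$
So $y_c\in B$.

The ring $B'=R[y_c,z_c]$ contains $p=ay_c+Q(z_c)$ and $z=z_c-cp$. Modulo $c^2B'$ we have $p\equiv Q(z_c)$, and hence $cp\equiv cq(z_c)$. So (4) also holds modulo $c^2B'$. It follows that $y=(p-q(z))/a\in B'$. Thus $B'=B$, and $g_c$ is an automorphism.

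The coordinate changes $(y,z)\to(p,z)\to(p,z_c)\to(y_c,z_c)$ over $K$ have Jacobians $a$, $1$ and $1/a$. So $g_c\in SG$.

The invariant rings of $\varphi^0$ and $g_c\varphi^0$ are $R[z]=B\cap K[z]$ and $R[z_c]=B\cap K[z_c]$. These are the invariant rings of the translations of types $e_c$ and $e_c'$. This proves the last assertion. ∎

**Lemma 5.2.**

*(a) If $\sigma\in G$ maps $w_c$ to $w_{\tilde c}$, then $\sigma(R)=R$ and $\sigma(c)\in k^*\tilde c$.*

*(b) The edges $e_c$ and $e'_c$ lie in different $G$-orbits.*

*Proof.* Write $M_j$ for the degree $j$ part of $\operatorname{gr}_{w_c}B$. By Proposition 3.1, $M_1=RZ\oplus RP$. The module $M_d$ is free with basis $Y,Z^{d-1}P,\dots,P^d$, and $Z^d=-c^2Y$.

(a) The element $\sigma$ preserves $K$, hence also $R$. It induces an isomorphism of graded rings that is semilinear over $R$. The quotient of $M_d$ by the span of all $d$-fold products of elements of $M_1$ is isomorphic to $R/(c^2)$. Comparing annihilators gives $\sigma(c^2)R=\tilde c^2R$. Unique factorization gives $\sigma(c)\in k^*\tilde c$.

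(b) For a direction $L$ at $w_c$, define the ideal
$$J(L)=\bigl(\xi(\ell^d)\ :\ \ell\in L\cap M_1,\ \xi\in\operatorname{Hom}_R(M_d,R)\bigr)\subset R.$$
If $\sigma$ fixes $w_c$, then $J(\sigma L)=\sigma(J(L))$.

For our two directions, $L\cap M_1$ is generated by $Z$ and by $Z+cP$, respectively. We have
$$Z^d=-c^2Y,\qquad(Z+cP)^d=-c^2Y+dc\,Z^{d-1}P+\dots+c^dP^d.$$
Since $d\in k^*$, the two ideals are $(c^2)$ and $(c)$. Their generators have different numbers of prime factors, counted with multiplicity. So no automorphism of $R$ carries one ideal to the other. An element carrying $e_c$ to $e'_c$ would fix $w_c$ and induce such an automorphism. ∎

Thus $e_c$ and $e'_c$ project to a circuit of length two in $G\backslash\mathcal T$.

We recall the structure theorem of Bass–Serre theory [Se, I.5.4]. Choose a maximal subtree of $G\backslash\mathcal T$ and a lift $\mathcal T_0\subset\mathcal T$ of it. For each remaining edge of the quotient, choose a lift $e$ with one end $v$ in $\mathcal T_0$. Choose $t_e\in G$ such that the other end is $t_ev'$ with $v'\in\mathcal T_0$. Then $G$ is the quotient of the free product of the stabilizers $G_v$, for $v\in\mathcal T_0$, and the free group on the letters $t_e$, by the following relations.

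- **(R1)** For each edge of $\mathcal T_0$, the two copies of its stabilizer are identified.
- **(R2)** For each chosen lift $e$ and each $h\in G_e\subset G_v$, the word $t_e^{-1}ht_e$ equals the corresponding element of $G_{v'}$.

**Proposition 5.3.** *Let $I$ be a set of nonzero multiples of $x_1\cdots x_m$ in $R$. Assume that the ideals $(c)$, for $c\in I$, lie in pairwise distinct $\operatorname{Aut}_k(R)$-orbits. Then the presentation can be chosen so that $o\in\mathcal T_0$ and, for each $c\in I$, the edge $e_c$ is a chosen lift with $v=o$ and $t_{e_c}=g_c$.*

*Consequently there is a homomorphism $\rho$ from $G$ to the free group on $I$ that kills all vertex stabilizers and sends $g_c$ to the generator indexed by $c$.*

*Proof.* By Lemma 5.2(a), the vertices $w_c$ lie in distinct orbits. By Lemma 5.1, the edge $g_c^{-1}e'_c$ joins $o$ to $g_c^{-1}w_c$. These edges therefore form a star that embeds in $G\backslash\mathcal T$. Extend its image to a maximal subtree, and extend the star to a lift $\mathcal T_0$ of that subtree.

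The images of $e_c$ and $e'_c$ have the same endpoints, and they are distinct by Lemma 5.2(b). So the image of $e_c$ is outside the maximal subtree. The ends of $e_c$ are $o$ and $g_c(g_c^{-1}w_c)$, so we may take $t_{e_c}=g_c$.

Define $\rho$ on the letters $g_c$ as stated. Send all other letters and all groups $G_v$, for $v\in\mathcal T_0$, to $1$. This respects (R1) and (R2). Every vertex stabilizer is conjugate to one of these $G_v$, so it is killed by $\rho$. ∎

For $n=3$, $q=z^2$ and $I=\{x_1\}$, expanding $y_c$ shows that $g_c$ is the automorphism (1). Proposition 5.3 and Theorem 4.4 prove the claim made about it.

To find a large set $I$, put $b=\prod_{i=1}^m x_i(x_i-1)$ and
$$\mathcal C=\{bh:\ h\in k[x_1]\text{ monic}\}.$$
This set has cardinality $\kappa$, and its elements generate distinct ideals.

**Lemma 5.4.** *For $c\in\mathcal C$, only finitely many $\sigma\in\operatorname{Aut}_k(R)$ satisfy $\sigma(b)\mid c$. Hence the stabilizer $\Gamma_c$ of the ideal $(c)$ in $\operatorname{Aut}_k(R)$ is finite, and only finitely many $\tilde c\in\mathcal C$ generate an ideal in the orbit of $(c)$.*

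*Proof.* Fix representatives for the finitely many prime factors of $c$. If $\sigma(b)\mid c$, then $\sigma(x_i)=\alpha f_1$ and $\sigma(x_i)-1=\beta f_2$, for two distinct representatives $f_1,f_2$ and some $\alpha,\beta\in k^*$. Since $f_1,f_2$ are linearly independent, the equation $\alpha f_1-\beta f_2=1$ determines $\alpha$ and $\beta$. So each $\sigma(x_i)$ has finitely many possible values.

The other assertions follow because $\sigma(\tilde c)\in k^*c$ implies $\sigma(b)\mid c$. ∎

**Proof of Theorem B.** By Lemma 5.4 there is a subset $I\subset\mathcal C$ of cardinality $\kappa$ satisfying the hypothesis of Proposition 5.3. The resulting $\rho$ kills all tame and locally finite elements, by Theorem 4.4. It maps $SG$ onto the free group, because every $g_c$ lies in $SG$. ∎

## 6. Exotic automorphisms: proof of Theorem C

Keep the set $I\subset\mathcal C$ from the proof of Theorem B. From now on take
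$$q=z^d+z^{d-2},\qquad d=\begin{cases}4&\text{if }\operatorname{char}k\ne2,\\5&\text{if }\operatorname{char}k=2.\end{cases}$$
The term $z^{d-2}$ removes the scaling symmetry of $z^d$. As a result the stabilizer of $e_c$ has a nontrivial centre, and we can perform Dehn twists along $e_c$.

**Lemma 6.1.** *Let $c\in I$ and $\sigma\in G_{e_c}$. Then $\sigma|_R\in\Gamma_c$, and*
$$\sigma(z)=\lambda z+\beta,\qquad\sigma(p)=p+\nu z+\eta,$$
*with $\lambda=\pm1$ and $\beta,\nu,\eta\in R$.*

*Proof.* The first assertion is Lemma 5.2(a). The element $\sigma$ acts bijectively and semilinearly on $V\cap B=R\oplus Rz\oplus Rp$. It preserves $R$. It also preserves $R\oplus Rz$, because it fixes the direction $KZ$. So
$$\sigma(z)=\lambda z+\beta,\qquad \sigma(p)=\mu p+\nu z+\eta,$$
with $\lambda,\mu\in R^*=k^*$ and $\beta,\nu,\eta\in R$.

Apply $\sigma$ to $p-q(z)=ay$ and use $\sigma(a)\in k^*a$. This gives
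$$\mu q(z)+\nu z+\eta-q(\lambda z+\beta)\in aB\cap R[z]=aR[z].$$
We compare coefficients modulo $a$, noting that $d-2\ge2$ and $aR\cap k=0$.

- The coefficient of $z^d$ gives $\mu=\lambda^d$.
- The coefficient of $z^{d-1}$ gives $d\lambda^{d-1}\beta\in aR$, so $\beta\in aR$.
- The coefficient of $z^{d-2}$ then gives $\mu=\lambda^{d-2}$.

Hence $\lambda^2=1$. If $d=4$, then $\mu=\lambda^4=1$. In characteristic two, $\lambda=1$ and again $\mu=1$. ∎

Put $N=|\Gamma_c|$. For $r\in k$, let $\gamma_c(r)$ be the elementary automorphism
$$y\mapsto y+r\,a^{N-1}.$$
Then $\gamma_c:(k,+)\to G_o$ is an injective homomorphism.

**Lemma 6.2.** *The element $\gamma_c(r)$ commutes with every $\sigma\in G_{e_c}$.*

*Proof.* The group $\Gamma_c$ acts on the line $ka$ by a character, so it fixes $a^N$. The automorphism $\gamma_c(r)$ is the identity on $R[z]$ and sends $p$ to $p+ra^N$.

By Lemma 6.1, $\sigma$ preserves $R[z]$. So $\sigma\gamma_c(r)$ and $\gamma_c(r)\sigma$ agree on $R[z]$. Both send $p$ to $p+\nu z+\eta+ra^N$. Since $R$, $z$ and $p$ generate $\operatorname{Frac}B$, the two automorphisms are equal. ∎

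**Proof of Theorem C.** Use the presentation of Proposition 5.3. For $u=(u_c)\in k^I$, define
$$\theta_u(g_c)=\gamma_c(u_c)\,g_c\qquad(c\in I).$$
Let $\theta_u$ be the identity on all other letters $t_e$ and on all groups $G_v$ with $v\in\mathcal T_0$.

The only relations affected are the relations (R2) for the edges $e_c$. For $h\in G_{e_c}$, Lemma 6.2 gives
$$(\gamma_c(u_c)g_c)^{-1}\,h\,(\gamma_c(u_c)g_c)=g_c^{-1}hg_c.$$
So $\theta_u$ is an endomorphism of $G$.

It fixes $G_o$ pointwise, hence fixes all tame elements. This is (1). In particular it fixes every $\gamma_c(r)$, so $\theta_u\theta_{u'}=\theta_{u+u'}$. Thus each $\theta_u$ is an automorphism, and $u\mapsto\theta_u$ is a homomorphism. It is injective because $\theta_u(g_c)\neq g_c$ when $u_c\ne0$.

By Theorem 4.4, a subgroup of bounded degree lies in $gG_vg^{-1}$ for some $g\in G$ and $v\in\mathcal T_0$. On this group $\theta_u$ is conjugation by $\theta_u(g)g^{-1}$. This is (2).

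For (3), suppose that $\theta_u$ is conjugation by a ring automorphism $\alpha$ of $B$. By (1), $\alpha$ commutes with all tame automorphisms. Put $B_i=k[x_j:j\ne i]$. This is the fixed ring of the group $\{x_i\mapsto x_i+h: h\in B_i\}$, so $\alpha(B_i)=B_i$. Taking intersections gives $\alpha(k)=k$ and $\alpha(k[x_i])=k[x_i]$. Hence $\alpha(x_i)=\lambda_ix_i+\mu_i$ with $\lambda_i\in k^*$ and $\mu_i\in k$.

Commutation with $x_i\mapsto x_i+h$ now says that $\alpha(h)=\lambda_ih$ for all $h\in B_i$. Taking $h=1$ gives $\lambda_i=1$. So $\alpha$ is the identity on every $B_i$. Therefore $\alpha=\mathrm{id}$ and $u=0$. ∎

## 7. Proof of Theorem D

We use the following criterion of Minasyan and Osin [MO, Theorem 2.1].

> Suppose a group acts minimally on a simplicial tree, fixes no end, and the pointwise stabilizer of some pair of vertices is finite. Then the group is virtually cyclic or acylindrically hyperbolic.

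Keep the notation of §6. Fix $c\in I$ and write $w=w_c$.

**A minimal subtree.** Concatenate the segments $g_c^j[o,g_co]$ for $j\in\mathbb Z$. The edges of the resulting path lie alternately in the orbits of $e_c$ and $e_c'$. These orbits are distinct, so the path never backtracks. Thus $g_c$ is hyperbolic and its axis contains $w$. Consequently $\mathcal T$ has a unique minimal $G$-invariant subtree, namely the union of the axes of hyperbolic elements. This subtree contains the orbit of $w$.

**No fixed end.** If $G$ fixed an end, signed translation towards that end would define a homomorphism $G\to\mathbb Z$. Each element of its kernel would fix a vertex. So $\rho$ would factor through a cyclic group, which is false. The existence of $\rho$ also shows that $G$ is not virtually cyclic.

**A finite stabilizer.** Let $\iota$ exchange $x_1$ and $y$. It is tame, so it fixes $o$. It does not preserve $K$, so $\iota w\ne w$. An element fixing both $w$ and $\iota w$ fixes the path $w,o,\iota w$. It therefore lies in $H\cap\iota H\iota^{-1}$, where $H=G_{e_c}$.

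Let $H_0\subset H$ consist of the elements with $\sigma|_R=\mathrm{id}$ and $\lambda=1$, in the notation of Lemma 6.1. This is a subgroup of finite index. So it suffices to show that $H_0\cap\iota H_0\iota^{-1}$ is trivial.

An element $\sigma$ of this intersection fixes $R$ and $y$, and sends $z$ to $z+\beta$. Hence
$$\sigma(p)-p=q(z+\beta)-q(z).$$
By Lemma 6.1 this polynomial has degree at most one in $z$. Its coefficient of $z^{d-1}$ is $d\beta$. So $\beta=0$ and $\sigma=\mathrm{id}$.

The criterion now shows that $G$ is acylindrically hyperbolic. By results of Dahmani, Guirardel and Osin, recalled in [MO, §3.2], an infinite normal subgroup of an acylindrically hyperbolic group is acylindrically hyperbolic, and such a group is never simple. This proves Theorem D. ∎
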